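\documentclass[11pt]{amsart}
\usepackage{amsmath, amssymb}
\newcommand{\ddbar}{\sqrt{-1}\partial\overline{\partial}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\diam}{\mathrm{diam}}
\newcommand{\ve}{\varepsilon}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\R}{\mathbb{R}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Collapsing at arbitrary nef classes]{Collapsing of Ricci-flat K\"ahler metrics at arbitrary nef classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the diameter of a Ricci-flat K\"ahler metric is determined, up to a dimensional constant, by the closed positive currents in its cohomology class. We then let the class degenerate to an arbitrary nef class, which need not come from a fibration. The metrics collapse to a point exactly when the limiting class contains a single closed positive current. In general all Gromov-Hausdorff limits have the same dimension, which can be read off from the currents and is at most twice the numerical dimension. Any two limits are related by a measure-preserving map which is bi-Lipschitz outside sets of small measure. When the dimension bound is attained, the limit is unique up to isometry.
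\end{abstract}

\maketitle

\section{Introduction}

We address two questions about Ricci-flat K\"ahler metrics on compact Calabi-Yau manifolds. The first is how to read the size of such a metric from its cohomology class. The second is what these metrics collapse to when the class approaches an arbitrary point of the boundary of the K\"ahler cone.

The second question is well understood when the limiting class is pulled back from the base of a holomorphic fibration. The metrics then converge to a canonical metric on the base away from the singular fibers \cite{To2, GTZ, TWY, HT}, and Tosatti-Zhang \cite{TZ} identified their blowup limits along the smooth fibers. The global Gromov-Hausdorff limit is described in \cite{STZ, Sz}, and its counterpart for the K\"ahler-Ricci flow in \cite{LTZ}. All of these works start from the fibration. For a general boundary class there is no fibration and no evident candidate for the limit; see the survey \cite{To3}. We will see that the closed positive currents in the limiting class can take the place of the fibration.

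We begin with the first question. Let $X$ be a compact connected K\"ahler $n$-manifold with $c_1(X)=0$ in $H^2(X,\R)$. By Yau's theorem \cite{Ya}, every K\"ahler class $A$ contains a unique Ricci-flat metric $\omega_A$. The normalized volume form $\mu=\omega_A^n/A^n$ is a probability measure that does not depend on $A$. For a pseudoeffective class $A\in H^{1,1}(X,\R)$, let $\D(A)$ be the set of functions $F\in L^1(X,\mu)$ such that
$$\int_XF\,d\mu=0,\qquad \ddbar F=T-T',$$
for some closed positive currents $T,T'\in A$. Following Sibony-Soldatenkov-Verbitsky \cite{SSV}, we put
$$\delta(A)=\sup_{F\in\D(A)}\int_X|F|\,d\mu.$$
The class $A$ is called {\em rigid} if it contains only one closed positive current, that is, if $\delta(A)=0$. No metric enters these definitions.

\begin{theorem}\label{main1}
There is a constant $C$, depending only on $n$, such that for every Calabi-Yau $n$-manifold $X$ and every K\"ahler class $A$ on $X$ we have
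\begin{equation}\label{formula}
C^{-1}\delta(A)\leq \diam(X,\omega_A)^2\leq C\delta(A).
\end{equation}
\end{theorem}

The constant is uniform in the complex structure as well as in the class. The closest earlier results are the upper bound for the diameter when $X$ is fixed and $A$ is bounded \cite{To1}, and the two-sided bound of Li-Tosatti \cite{LT} along one-parameter polarized degenerations. For polarized manifolds, \eqref{formula} can be written in terms of sections.

\begin{corollary}\label{polar}
If $L\to X$ is ample, then $\diam(X,\omega_{c_1(L)})^2$ is comparable, with constants depending only on $n$, to
$$\sup_{\ell\geq 1}\ \sup_{\sigma,\sigma'\in H^0(X,L^\ell)\setminus\{0\}}\ \frac1\ell\int_X\left|\,\log\Big|\frac{\sigma}{\sigma'}\Big|-\int_X\log\Big|\frac{\sigma}{\sigma'}\Big|\,d\mu\,\right|d\mu .$$
\end{corollary}

We turn to the second question. Fix $X$ and a nef class $\alpha\in H^{1,1}(X,\R)$. Let $\nu(\alpha)$ be its numerical dimension, the largest $j$ with $\alpha^j\neq 0$. We call a sequence of K\"ahler classes $A_i\to\alpha$ {\em admissible} if $A_i-\alpha$ is nef for all $i$. The main example is $A_i=\alpha+t_i[\omega]$, with $\omega$ K\"ahler and $t_i\to 0$.

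\begin{corollary}\label{rigid}
For a nef class $\alpha$ the following are equivalent:
\begin{itemize}
\item[(a)] $\alpha$ is rigid;
\item[(b)] $\diam(X,\omega_{A_i})\to 0$ for some admissible sequence;
\item[(c)] $\diam(X,\omega_{A_i})\to 0$ for every sequence of K\"ahler classes $A_i\to\alpha$.
\end{itemize}
\end{corollary}

For $K3$ surfaces, the equivalence of rigidity and collapse to a point is due to Fu-Ouyang \cite{FO}, who use the fibration structures of collapsing $K3$ surfaces. Many classes on $K3$ surfaces and hyperk\"ahler manifolds are known to be rigid \cite{FT, SSV}, and Corollary \ref{rigid} applies to all of them.

By a {\em limit at $\alpha$} we mean a measured Gromov-Hausdorff limit $(Y,d,m)$ of $(X,\omega_{A_i},\mu)$ along an admissible sequence. Every admissible sequence has a convergent subsequence. After passing to a further subsequence, the Gromov-Hausdorff approximations converge almost everywhere to a map $\pi:X\to Y$ with $\pi_*\mu=m$ (Lemma \ref{proj}), and we regard $\pi$ as part of the limit. By \cite{CC, CN}, the measure $m$ is rectifiable of a well-defined dimension, which we denote by $\dim Y$.

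Let $k(\alpha)$ be the largest $j$ for which there are $F_1,\dots,F_j\in\D(\alpha)$ such that $(F_1,\dots,F_j)_*\mu$ is not singular with respect to Lebesgue measure on $\R^j$. If there is no such $j\geq 1$, put $k(\alpha)=0$. Thus $k(\alpha)$ counts the independent potentials in $\alpha$, much as the algebraic dimension counts independent meromorphic functions.

\begin{theorem}\label{main2}
Let $\alpha$ be any nef class on a Calabi-Yau manifold, and let $(Y,d,m)$ be any limit at $\alpha$. Then $\pi^*L^1(Y,m)$ is the closed linear span in $L^1(X,\mu)$ of $\D(\alpha)$ and the constants, and
$$\dim Y=k(\alpha).$$
\end{theorem}

So the measure space $(Y,m)$ is the quotient of $(X,\mu)$ by the $\sigma$-algebra generated by $\D(\alpha)$. In particular neither it nor $\dim Y$ depends on the sequence. Our last result compares the distances on different limits.

\begin{theorem}\label{main3}
Let $(Y,d,m)$ and $(Y',d',m')$ be two limits at $\alpha$, with maps $\pi$ and $\pi'$. Then there is an isomorphism of measure spaces $\Phi:Y\to Y'$ with $\pi'=\Phi\circ\pi$ almost everywhere, and the following hold.
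\begin{itemize}
\item[(a)] For each $0<\eta<1$, the map $\Phi$ is $C\eta^{-1/2}$-bi-Lipschitz on a set of measure at least $1-\eta$, where $C$ depends only on $n$.
\item[(b)] The Hilbert-Schmidt norm of its differential satisfies
\begin{equation}\label{energy}
\int_Y|d\Phi|^2\,dm\leq 2\nu(\alpha).
\end{equation}
\item[(c)] We have $k(\alpha)\leq 2\nu(\alpha)$. If equality holds, then $\Phi$ agrees almost everywhere with an isometry. In that case all admissible sequences converge, and they have the same limit.
\end{itemize}
\end{theorem}

Equality holds in (c) for classes that come from fibrations (Remark \ref{lower}). Smaller values of $k(\alpha)$ occur, including odd ones. For instance, if $X$ is a torus and $\alpha$ is a constant semipositive form, then $Y$ is the quotient of $X$ by the closure of the subgroup tangent to $\ker\alpha$.

These results stop short of a complete answer. When $0<k(\alpha)<2\nu(\alpha)$ we do not prove that $\Phi$ is an isometry, or even a homeomorphism. We also do not prove that the metrics converge as currents, which is asked in \cite[\S 3.2]{To3}.

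Two observations drive the proofs. The first is that the complex Monge-Amp\`ere equation is approximated by its linearization in $L^1$, with a quadratic error that is independent of the geometry (Lemma \ref{linear}). This turns functions with bounded Laplacian into potentials, and potentials survive the degeneration. Auxiliary Monge-Amp\`ere equations were used to estimate Green's functions by Guo-Phong-Sturm \cite{GPS}, and our argument is related to theirs. The second observation is that the energy of the identity map between two K\"ahler metrics is cohomological. We transfer this to the limits, with no loss in the constant, by means of the Fisher metric of the heat kernel.

Section \ref{diameter} contains the proofs of Theorem \ref{main1} and its two corollaries. We prove Theorem \ref{main2} in Section \ref{limits} and Theorem \ref{main3} in Section \ref{comparison}.

\section{Estimates for the diameter}\label{diameter}

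In this section $C$ and $c$ are positive constants that depend only on $n$. Let $\omega=\omega_A$, let $g$ be the associated Riemannian metric, and let $D$ be its diameter. We write $\Delta$ for the Riemannian Laplacian, so that $\tr_\omega(\ddbar u)=\frac12\Delta u$. All $L^p$ norms are taken with respect to $\mu$, and $\|e\|_1$ also denotes the total variation of a signed measure $e$. Let $H_\tau=e^{\tau\Delta}$, and let $G=\int_0^\infty H_\tau\,d\tau$ be the inverse of $-\Delta$ on measures of total mass zero.

The first lemma is standard.

\begin{lemma}\label{green}
If $e$ has total mass zero, then
\begin{equation}\label{greenest}
\|Ge\|_1\leq CD^2\|e\|_1,\qquad \|\nabla Ge\|_1\leq CD\|e\|_1.
\end{equation}
In particular, every $F\in\D(A)$ satisfies $\|F\|_1\leq CD^2$ and $\|\nabla F\|_1\leq CD$.
\end{lemma}

\begin{proof}
Since the Ricci curvature is nonnegative, the Li-Yau estimates \cite{LY} and the Bishop-Gromov inequality give
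$$\|\nabla H_\tau e\|_1\leq C\tau^{-1/2}\|e\|_1,\qquad \|H_{D^2}e\|_2\leq C\|e\|_1,\qquad \lambda_1\geq cD^{-2},$$
where $\lambda_1$ is the first nonzero eigenvalue of $-\Delta$. The last two bounds, and the fact that $H_\tau$ contracts $L^1$, imply $\|H_\tau e\|_1\leq Ce^{-c\tau/D^2}\|e\|_1$ for all $\tau>0$. Writing $H_\tau=H_{\tau/2}H_{\tau/2}$ we also get
$$\|\nabla H_\tau e\|_1\leq C\tau^{-1/2}e^{-c\tau/D^2}\|e\|_1.$$
Integration in $\tau$ gives \eqref{greenest}.

If $T\in A$ is closed and positive, then $(\tr_\omega T)\mu$ is a positive measure of mass $n$. Hence $\|\Delta F\|_1\leq 4n$ for $F\in\D(A)$, and $F=-G(\Delta F)$.
\end{proof}

The next lemma goes in the opposite direction, from functions to potentials.

\begin{lemma}\label{linear}
Let $h$ be a smooth function with $|h|\leq 1$ and $\int_Xh\,d\mu=0$. Then there is a smooth $v\in\D(A)$ such that
\begin{equation}\label{linest}
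\|\Delta v-h\|_1\leq \int_Xh^2\,d\mu.
\end{equation}
\end{lemma}

\begin{proof}
By Yau's theorem we can solve
$$(\omega+\ddbar v)^n=\left(1+\tfrac h2\right)\omega^n,\qquad \omega+\ddbar v>0,\qquad\int_Xv\,d\mu=0.$$
Then $v\in\D(A)$. We use the arithmetic-geometric mean inequality, and the inequality $\log(1+x)\geq x-x^2$ for $x\geq-\frac12$, to get
$$\tfrac12\Delta v\geq n\left(\left(1+\tfrac h2\right)^{1/n}-1\right)\geq\log\left(1+\tfrac h2\right)\geq \tfrac h2-\tfrac{h^2}4 .$$
Thus $e=\Delta v-h$ satisfies $e\geq -h^2/2$. Since $e$ has integral zero, $\|e\|_1$ is twice the integral of its negative part, and \eqref{linest} follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
The bound $\delta(A)\leq CD^2$ is part of Lemma \ref{green}.

For the other bound, choose $x_0,x_1$ at distance $D$, and subtract from $D^{-1}d(x_0,\cdot)$ its mean. The values of this function on $B(x_0,D/4)$ and on $B(x_1,D/4)$ differ by at least $1/2$. Each of these balls has measure at least $4^{-2n}$. After smoothing we obtain a function $h$ of mean zero with
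$$|h|\leq 2,\qquad\int_Xh^2\,d\mu\geq c,\qquad\int_X|\nabla h|^2\,d\mu\leq 2D^{-2}.$$
By the Cauchy-Schwarz inequality,
$$\left(\int_Xh^2d\mu\right)^2=\left(\int_X\langle\nabla h,\nabla Gh\rangle\, d\mu\right)^2\leq\int_X|\nabla h|^2d\mu\int_Xh\,Gh\,d\mu,$$
and therefore $\|Gh\|_1\geq cD^2$.

Apply Lemma \ref{linear} to $\ve h$, where $0<\ve\leq\frac12$. We get $v\in\D(A)$ with $v=-G(\ve h+e)$ and $\|e\|_1\leq4\ve^2$. By \eqref{greenest},
$$\delta(A)\geq\|v\|_1\geq c\ve D^2-C\ve^2D^2.$$
It remains to choose $\ve$ small, depending only on $n$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{polar}]
The currents $\ell^{-1}[\sigma=0]$, with $\sigma\in H^0(X,L^\ell)\setminus\{0\}$, are weakly dense among the closed positive currents in $c_1(L)$. Indeed K\"ahler forms are dense \cite{BK}, and each K\"ahler form in $c_1(L)$ is a limit of such currents \cite{SZ}. Weak convergence of these currents implies $L^1$ convergence of their normalized potentials. By the Poincar\'e-Lelong formula, the supremum in the statement is therefore a fixed numerical multiple of $\delta(c_1(L))$.
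\end{proof}

We record two elementary properties of the sets $\D(A)$; compare \cite[\S 3]{SSV}.

\begin{lemma}\label{compact}
{\rm (a)} If $A$ and $B-A$ are pseudoeffective, then $\D(A)\subset\D(B)$.

{\rm (b)} If $A_i\to A$ are pseudoeffective classes and $F_i\in\D(A_i)$, then a subsequence of $F_i$ converges in $L^1$ to an element of $\D(A)$.
\end{lemma}

\begin{proof}
For (a), add one closed positive current in $B-A$ to both $T$ and $T'$. For (b), choose smooth representatives $\theta_i\in A_i$ converging smoothly to $\theta\in A$. Write $F_i=\psi_i-\psi_i'$, where $\psi_i,\psi_i'$ are $\theta_i$-plurisubharmonic with mean zero. These functions are precompact in $L^1$ \cite{GZ}, and their limits are $\theta$-plurisubharmonic.
\end{proof}

\begin{proof}[Proof of Corollary \ref{rigid}]
By Lemma \ref{compact}, $\limsup\delta(A_i)\leq\delta(\alpha)$ whenever $A_i\to\alpha$, and $\delta(A_i)\geq\delta(\alpha)$ if the sequence is admissible. By Theorem \ref{main1}, the first inequality shows that (a) implies (c), and the second shows that (b) implies (a). Clearly (c) implies (b).
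\end{proof}

The same argument shows that the diameters are bounded along any sequence $A_i\to\alpha$, and that every limit $Y$ at $\alpha$ satisfies $C^{-1}\delta(\alpha)\leq\diam(Y)^2\leq C\delta(\alpha)$.

\begin{remark}
Admissibility cannot be dropped from (b). Let $X$ be an elliptic $K3$ surface with an automorphism $\gamma$ of infinite order that acts by translations on the fibers, and let $A$ be a K\"ahler class. The classes $i^{-2}(\gamma^i)^*A$ converge to a positive multiple of the fiber class \cite{FT, To3}, which is not rigid. Their Ricci-flat metrics are isometric to $i^{-2}\omega_A$, so they shrink to a point.
\end{remark}

\section{Potentials on collapsed limits}\label{limits}

In this section we prove Theorem \ref{main2}. Fix an admissible sequence $A_i$. Write $\omega_i$, $g_i$, $d_i$, $\Delta_i$, $G_i$ for the objects attached to $\omega_{A_i}$, and suppose that $(X,d_i,\mu)$ converges to $(Y,d,m)$. This means that there are Borel $\ve_i$-isometries $\pi_i:(X,d_i)\to Y$, with $\ve_i\to 0$, such that $(\pi_i)_*\mu\to m$ weakly.

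We say that functions $u_i$ on $X$ converge uniformly to a continuous function $u$ on $Y$ if $\sup_X|u_i-u\circ\pi_i|\to0$. By the Arzel\`a-Ascoli theorem, every uniformly bounded sequence of $\lambda$-Lipschitz functions on $(X,d_i)$ has a subsequence that converges uniformly to a $\lambda$-Lipschitz function on $Y$. We pass to subsequences without changing notation.

Let $\mathcal M$ denote the Hardy-Littlewood maximal operator. On $(X,g_i,\mu)$ it is of weak type $(1,1)$. By Buser's Poincar\'e inequality \cite{Bu} and \cite[\S 3]{HK}, every $u\in W^{1,1}$ satisfies
\begin{equation}\label{pointwise}
|u(x)-u(x')|\leq C\,d_i(x,x')\big(\mathcal M|\nabla u|(x)+\mathcal M|\nabla u|(x')\big)
\end{equation}
at its Lebesgue points. The constants in both statements depend only on $n$.

We also use the following facts about limits of manifolds with nonnegative Ricci curvature. They are trivial if $Y$ is a point.
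\begin{itemize}
\item[(L1)] {\em Rectifiability} \cite{CC, CN}. There is an integer $k=\dim Y$ such that almost all of $Y$ is covered by countably many Borel sets $E$, each with a bi-Lipschitz chart $E\to\R^k$ that sends $m|_E$ to an absolutely continuous measure. The charts define tangent spaces $T_yY$ for almost every $y$. These carry Euclidean norms, and the Dirichlet form of $Y$ is $\E(u)=\int_Y|du|^2dm$ on $W^{1,2}(Y)$. Two functions in $W^{1,2}(Y)$ have the same differential almost everywhere on the set where they agree.
\item[(L2)] {\em Poincar\'e inequality} \cite{CC, HK}. The measure $m$ is doubling, and \eqref{pointwise} holds for Lipschitz functions on $Y$ with $\mathcal M(|du|^2)^{1/2}$ in place of $\mathcal M|\nabla u|$.
\item[(L3)] {\em Spectral convergence} \cite{CC, Di}. Along a subsequence, there are orthonormal bases of eigenfunctions $e_{l,i}$ of $-\Delta_i$ that converge uniformly to an orthonormal basis of Lipschitz eigenfunctions $e_l$ on $Y$. The eigenvalues converge, $\lambda_{l,i}\to\lambda_l$, and for each $\tau>0$ the heat kernels converge uniformly. Finite linear combinations of the $e_l$ are dense in $W^{1,2}(Y)$.
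\item[(L4)] {\em Sobolev-to-Lipschitz property} \cite{AGS}. If $u\in W^{1,2}(Y)$ and $|du|\leq1$ almost everywhere, then $u$ has a $1$-Lipschitz representative.
\end{itemize}

We first construct the map $\pi$.

\begin{lemma}\label{proj}
Along a subsequence, $\pi_i$ converges $\mu$-almost everywhere to a map $\pi:X\to Y$, and $\pi_*\mu=m$.
\end{lemma}

\begin{proof}
Fix a Ricci-flat metric $\omega_X$ on $X$. Let $\{y_a\}$ be a countable dense subset of $Y$, choose $x_{a,i}$ with $\pi_i(x_{a,i})\to y_a$, and put $u_{a,i}=d_i(x_{a,i},\cdot)$. These functions are uniformly bounded, and
$$\int_X|\nabla u_{a,i}|^2_{\omega_X}\,d\mu\leq\int_X\tr_{\omega_X}\omega_i\,d\mu=n\,\frac{A_i\cdot[\omega_X]^{n-1}}{[\omega_X]^n}$$
is bounded. By Rellich's theorem and a diagonal argument, we may assume that $u_{a,i}$ converges almost everywhere for each $a$.

Then, for almost every $x$, the sequence $d(\pi_i(x),y_a)$ converges for all $a$. Any two cluster points of $\pi_i(x)$ thus have the same distance to every $y_a$, so they coincide. Since $Y$ is compact, $\pi_i(x)$ converges. The identity $\pi_*\mu=m$ follows by dominated convergence.
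\end{proof}

In particular, if $u_i$ converges uniformly to $u$, then $u_i\to u\circ\pi$ in every $L^p(\mu)$ with $p<\infty$.

\begin{lemma}\label{descend}
Suppose that $F_i\to F$ in $L^1(X,\mu)$ and that $\int_X|\nabla F_i|_{g_i}d\mu\leq\Lambda$. Then $F=u\circ\pi$ for some $u\in L^1(Y,m)$. For every $\lambda>0$, the function $u$ agrees with a $\lambda$-Lipschitz function outside a set of measure at most $C\Lambda/\lambda$, where $C=C(n)$.
\end{lemma}

\begin{proof}
By \eqref{pointwise} and the weak maximal inequality, $F_i$ is $\lambda$-Lipschitz on a set $E_i$ with $\mu(X\setminus E_i)\leq C_0\Lambda/\lambda$. If we take $C=2C_0$, it is enough to consider those $\lambda$ with $C_0\Lambda/\lambda\leq\frac12$.

Extend $F_i|_{E_i}$ to a $\lambda$-Lipschitz function $\tilde F_i$ on $(X,d_i)$. At some point of $E_i$ we have $|F_i|\leq 4\|F_i\|_1$, so the $\tilde F_i$ are uniformly bounded. A subsequence converges uniformly to a $\lambda$-Lipschitz function $u_\lambda$ on $Y$. The difference $\tilde F_i-F_i$ vanishes on $E_i$ and tends to $u_\lambda\circ\pi-F$ in measure. Hence
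$$\mu\{F\neq u_\lambda\circ\pi\}\leq C_0\Lambda/\lambda.$$
Letting $\lambda\to\infty$ shows that $F$ is measurable with respect to $\pi$, up to a null set. So $F=u\circ\pi$, and the displayed inequality is the required estimate.
\end{proof}

By Lemma \ref{compact}(a), every $F\in\D(\alpha)$ lies in $\D(A_i)$ for all $i$. Lemmas \ref{green} and \ref{descend}, applied to the constant sequence $F$, show that $F$ descends to $Y$ and is Lipschitz there outside sets of arbitrarily small measure. The following proposition says that the functions obtained in this way are plentiful.

\begin{proposition}\label{approx}
Let $f$ be a Lipschitz function on $Y$ with mean zero, and let $\eta>0$. Then there are $F=u\circ\pi\in\D(\alpha)$ and $M>0$ such that $\|Mu-f\|_{L^1(m)}\leq\eta$ and $Mu-f$ is $\eta$-Lipschitz on a set of measure at least $1-\eta$.
\end{proposition}

\begin{proof}
By (L3) we can approximate $f$ in $W^{1,2}(Y)$ by a finite linear combination of nonconstant eigenfunctions. By (L2), if the approximation is good enough, the error has small $L^1$ norm and has small Lipschitz constant outside a set of small measure. So we may assume that $f=\sum_lc_le_l$ is itself such a combination.

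Put $f_i=\sum_lc_le_{l,i}$ and $h_i=\Delta_if_i$. The functions $h_i$ are smooth, have mean zero, and satisfy $|h_i|\leq\Lambda$ for some $\Lambda$ independent of $i$. For $0<\ve<1/\Lambda$, Lemma \ref{linear} gives $v_i\in\D(A_i)$ with
$$\Delta_iv_i=\ve h_i+r_i,\qquad\|r_i\|_1\leq\ve^2\Lambda^2.$$
Therefore $\ve^{-1}v_i-f_i=-\ve^{-1}G_ir_i$. The diameters are bounded, so \eqref{greenest} gives
\begin{equation}\label{close}
\|\ve^{-1}v_i-f_i\|_1+\int_X|\nabla(\ve^{-1}v_i-f_i)|_{g_i}\,d\mu\leq C'\ve,
\end{equation}
with $C'$ independent of $i$ and $\ve$.

Fix $\ve$. By Lemma \ref{compact}(b), a subsequence of $v_i$ converges in $L^1$ to some $F\in\D(\alpha)$, and we know that $F=u\circ\pi$. Also $f_i\to f\circ\pi$. By \eqref{close} we have $\|\ve^{-1}u-f\|_{L^1(m)}\leq C'\ve$. By \eqref{close} and Lemma \ref{descend}, the function $\ve^{-1}u-f$ is $\eta$-Lipschitz outside a set of measure $CC'\ve/\eta$. Take $\ve$ small and $M=\ve^{-1}$.
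\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
We have seen that $\D(\alpha)\subset\pi^*L^1(Y,m)$. Lipschitz functions are dense in $L^1(Y,m)$, so Proposition \ref{approx} gives the first assertion.

Let $k=\dim Y$, and let $F_a=u_a\circ\pi\in\D(\alpha)$ for $1\leq a\leq j$. By (L1) and Lemma \ref{descend}, almost all of $Y$ is covered by countably many sets which are bi-Lipschitz to subsets of $\R^k$ and on which $(u_1,\dots,u_j)$ is Lipschitz. Thus
$$(F_1,\dots,F_j)_*\mu=(u_1,\dots,u_j)_*m$$
is carried by a set of $\sigma$-finite $k$-dimensional Hausdorff measure. It is singular if $j>k$, and so $k(\alpha)\leq k$.

For the reverse inequality we may assume $k\geq1$. Take a set $E$ as in (L1) with $m(E)>0$, and let $f=(f_1,\dots,f_k)$ be its chart. Extend the $f_a$ to Lipschitz functions on $Y$, and subtract constants so that they have mean zero. There is $b>0$ such that $|f(y)-f(y')|\geq b\,d(y,y')$ on $E$. Apply Proposition \ref{approx} to each $f_a$, with
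$$\eta<\min\left(\frac{m(E)}{k},\frac{b}{2\sqrt k}\right).$$
We obtain $F_a=u_a\circ\pi\in\D(\alpha)$ and $M_a>0$ such that $U=(M_1u_1,\dots,M_ku_k)$ is bi-Lipschitz on a subset $E'\subset E$ of positive measure.

Now $U\circ f^{-1}$ is a bi-Lipschitz map between subsets of $\R^k$, and $f_*(m|_{E'})$ is absolutely continuous. Hence so is $U_*(m|_{E'})$. It follows that $(F_1,\dots,F_k)_*\mu$ is not singular, and so $k(\alpha)\geq k$.
\end{proof}

\begin{remark}\label{lower}
Suppose that $\phi:X\dashrightarrow\mathbb{CP}^N$ is a meromorphic map with image of dimension $q$, and that $\alpha-\ve[\phi^*\omega_{FS}]$ is pseudoeffective for some $\ve>0$. Then $k(\alpha)\geq2q$.

To see this, choose affine coordinates whose pullbacks $z_1,\dots,z_q$ satisfy $dz_1\wedge\dots\wedge dz_q\not\equiv0$. After subtracting their means and multiplying by a small constant, the $2q$ functions $\log|z_a|$ and $\log|z_a-1|$ belong to $\D(\alpha)$. Together they define a submersion to $\R^{2q}$ on a nonempty open set.

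In particular, if $\alpha$ is the pullback of an ample class under a fibration, then $k(\alpha)\geq2\nu(\alpha)$, and equality holds by Theorem \ref{main3}(c).
\end{remark}

\section{Comparison of collapsed limits}\label{comparison}

In this section we prove Theorem \ref{main3}. Let $A_i$ and $A'_i$ be admissible sequences, possibly equal, that define the limits $Y$ and $Y'$. Objects attached to the second sequence carry a prime. We write $\nu=\nu(\alpha)$ and $k=k(\alpha)$.

\begin{lemma}\label{trace}
After replacing $A_i'$ by a subsequence, the functions $\rho_i=\tr_{g_i}g_i'$ satisfy
\begin{equation}\label{traceest}
\int_X\rho_i\,d\mu\leq2\nu+\frac1i.
\end{equation}
\end{lemma}

\begin{proof}
The Riemannian trace is twice the Hermitian one. For fixed $i$ we therefore have
$$\int_X\tr_{g_i}g'_j\,d\mu=2n\,\frac{A_j'\cdot A_i^{n-1}}{A_i^n}\longrightarrow 2n\,\frac{\alpha\cdot A_i^{n-1}}{A_i^n}\qquad\text{as }j\to\infty.$$
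Write $A_i=\alpha+\beta$ with $\beta$ nef. The numbers $\alpha^p\cdot\beta^{n-p}$ are nonnegative and vanish for $p>\nu$. Hence
$$n\,\alpha\cdot A_i^{n-1}=\sum_{p=0}^\nu p\binom np\alpha^p\cdot\beta^{n-p}\leq\nu A_i^n.$$
Now choose $j=j(i)$ large and increasing in $i$.
\end{proof}

Passing to this subsequence does not change $Y'$ or $\pi'$. The roles of the two sequences can be exchanged, at the cost of a different choice of subsequences. So whatever we prove about the pair $(\pi,\pi')$ also holds for $(\pi',\pi)$.

\begin{proof}[Proof of Theorem \ref{main3}(a)]
For $x\in X$, the function $u=d_i'(x,\cdot)$ is Lipschitz and satisfies $|\nabla u|^2_{g_i}\leq\rho_i$. So \eqref{pointwise} gives
$$d_i'(x,x')\leq C\,d_i(x,x')\big(\mathcal M\rho_i(x)^{1/2}+\mathcal M\rho_i(x')^{1/2}\big).$$
By \eqref{traceest} and the weak maximal inequality, there are sets $E_i$ with $\mu(E_i)\geq1-\eta/2$ on which $d_i'\leq C\eta^{-1/2}d_i$. Here $C=C(n)$.

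The measures $(\pi_i,\pi_i')_*\mu$ on $Y\times Y'$ converge weakly to $\sigma=(\pi,\pi')_*\mu$. Along a subsequence, the closures of the sets $(\pi_i,\pi_i')(E_i)$ converge in the Hausdorff sense to a compact set $\Gamma\subset Y\times Y'$. Every closed neighborhood of $\Gamma$ contains these sets for large $i$, so $\sigma(\Gamma)\geq1-\eta/2$. Any two points $(y_1,y_1')$ and $(y_2,y_2')$ of $\Gamma$ satisfy
$$d'(y_1',y_2')\leq C\eta^{-1/2}d(y_1,y_2).$$
Exchange the two limits and intersect the resulting sets. We find a compact set $\Gamma_\eta$ with $\sigma(\Gamma_\eta)\geq1-\eta$ which is the graph of a $C\eta^{-1/2}$-bi-Lipschitz map.

Thus, outside a set of measure $\eta$, each of $\pi$ and $\pi'$ is a Borel function of the other. Since $\eta$ is arbitrary, $\pi'=\Phi\circ\pi$ almost everywhere for an isomorphism of measure spaces $\Phi:Y\to Y'$. The set of $y$ with $(y,\Phi(y))\in\Gamma_\eta$ has measure $\sigma(\Gamma_\eta)$, which proves (a).
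\end{proof}

By (a), (L1) and Rademacher's theorem, $\Phi$ has an invertible differential $d\Phi:T_yY\to T_{\Phi(y)}Y'$ at almost every $y$. If $u$ is Lipschitz on $Y'$ and $u\circ\Phi\in W^{1,2}(Y)$, then the locality in (L1) gives
\begin{equation}\label{chain}
d(u\circ\Phi)=du\circ d\Phi\quad\text{almost everywhere.}
\end{equation}

We will also need the lower semicontinuity of the energy. If $u_i\to u\circ\pi$ in $L^2(\mu)$, then
\begin{equation}\label{lsc}
\E(u)\leq\liminf_{i\to\infty}\int_X|\nabla u_i|^2_{g_i}\,d\mu,
\end{equation}
and $u\in W^{1,2}(Y)$ when the right side is finite. Indeed, for every $N$ the integral on the right is at least $\sum_{l\leq N}\lambda_{l,i}\langle u_i,e_{l,i}\rangle^2$, and by (L3) this sum converges to $\sum_{l\leq N}\lambda_l\langle u,e_l\rangle^2$.

To get the exact constant in \eqref{energy}, we use maps from $Y'$ to a Hilbert space which are almost isometric infinitesimally, and which are limits of $1$-Lipschitz maps on $(X,g_i')$. Let $H'_\tau(y,z)$ be the heat kernel of $Y'$, and define
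$$\Psi_\tau:Y'\to L^2(Y',m'),\qquad\Psi_\tau(y)=\big(8\tau H'_\tau(y,\cdot)\big)^{1/2}.$$
Let $\Psi_{\tau,l}=\langle\Psi_\tau,e_l'\rangle$ be its components.

\begin{lemma}\label{fisher1}
The map $\Psi_\tau$ is $1$-Lipschitz, each $\Psi_{\tau,l}\circ\Phi$ lies in $W^{1,2}(Y)$, and
\begin{equation}\label{sum}
\sum_l\E(\Psi_{\tau,l}\circ\Phi)\leq2\nu.
\end{equation}
\end{lemma}

\begin{proof}
Let $H$ be the heat kernel of $(X,g_i',\mu)$ at time $\tau$, and use the same letter for the corresponding operator. Since the Ricci curvature is nonnegative, the reverse Poincar\'e inequality \cite[\S 4.7]{BGL} holds:
$$2\tau|\nabla Hf|^2\leq H(f^2)-(Hf)^2.$$
Given $w\in T_xX$, apply it at $x$ to the function $f=\partial_wH(x,\cdot)/H(x,\cdot)$. With
$$I=\int_X\frac{(\partial_wH(x,z))^2}{H(x,z)}\,d\mu(z),$$
we have $Hf(x)=0$, $H(f^2)(x)=I$ and $\partial_w(Hf)=I$. Hence $2\tau I\leq|w|^2_{g_i'}$. This says that the map $x\mapsto(8\tau H(x,\cdot))^{1/2}\in L^2(X,\mu)$ is $1$-Lipschitz for $g_i'$.

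Let $\Psi_{\tau,l,i}$ be the components of this map in the basis $e'_{l,i}$. By Bessel's inequality, for every $N$ we have
$$\sum_{l\leq N}d\Psi_{\tau,l,i}\otimes d\Psi_{\tau,l,i}\leq g_i'.$$
By (L3), $\Psi_{\tau,l,i}$ converges uniformly to $\Psi_{\tau,l}$. It follows that $\Psi_\tau$ is $1$-Lipschitz. Taking the trace of the last inequality with respect to $g_i$ and using \eqref{traceest}, we get
$$\sum_{l\leq N}\int_X|\nabla\Psi_{\tau,l,i}|^2_{g_i}\,d\mu\leq2\nu+\frac1i.$$
Moreover $\Psi_{\tau,l,i}\to\Psi_{\tau,l}\circ\pi'=(\Psi_{\tau,l}\circ\Phi)\circ\pi$ in $L^2(\mu)$. Now apply \eqref{lsc} and let $N\to\infty$.
\end{proof}

Lipschitz maps from subsets of $\R^k$ to a Hilbert space are differentiable almost everywhere. So $d\Psi_\tau$ exists almost everywhere on $Y'$, and $|d\Psi_\tau(w)|^2=\sum_l(d\Psi_{\tau,l}(w))^2$. The next lemma is a form of the Cram\'er-Rao inequality.

\begin{lemma}\label{fisher2}
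There is a sequence $\tau_j\to0$ such that, for almost every $y\in Y'$ and all $w\in T_yY'$,
$$\liminf_{j\to\infty}|d\Psi_{\tau_j}(w)|\geq|w|.$$
\end{lemma}

\begin{proof}
Let $f$ be a finite linear combination of the $e_l'$ with rational coefficients. We have
$$H'_\tau f(y)=\frac1{8\tau}\int_{Y'}f\,\Psi_\tau(y)^2\,dm',\qquad\int_{Y'}\Psi_\tau(y)^2\,dm'=8\tau.$$
Differentiating both identities at a point where $d\Psi_\tau$ exists, we get
$$d(H'_\tau f)(w)=\frac1{4\tau}\int_{Y'}\big(f-H'_\tau f(y)\big)\,\Psi_\tau(y)\,d\Psi_\tau(w)\,dm'.$$
By the Cauchy-Schwarz inequality,
\begin{equation}\label{cr}
|d(H'_\tau f)(w)|\leq V_\tau(y)^{1/2}\,|d\Psi_\tau(w)|,
\end{equation}
where
$$V_\tau=\frac{H'_\tau(f^2)-(H'_\tau f)^2}{2\tau}=\frac1\tau\int_0^\tau H'_s\big(|dH'_{\tau-s}f|^2\big)\,ds.$$

As $\tau\to0$ we have $d(H'_\tau f)\to df$ in $L^2$ and $V_\tau\to|df|^2$ in $L^1$. There are only countably many $f$, so we can choose $\tau_j\to0$ along which both convergences hold almost everywhere for all of them. Then \eqref{cr} gives
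$$|df(w)|\leq|df|\,\liminf_{j\to\infty}|d\Psi_{\tau_j}(w)|$$
whenever the lower limit is finite. Our functions $f$ are dense in $W^{1,2}(Y')$, and so their differentials are dense in $T_y^*Y'$ for almost every $y$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}(b) and (c)]
Let $w_1,\dots,w_k$ be a measurable orthonormal frame on $Y$. We use in turn Lemma \ref{fisher2} with Fatou's lemma, the chain rule \eqref{chain}, and \eqref{sum}:
\[\begin{split}
\int_Y|d\Phi|^2\,dm&=\int_Y\sum_a|d\Phi(w_a)|^2\,dm\leq\liminf_{j\to\infty}\int_Y\sum_a\big|d\Psi_{\tau_j}(d\Phi(w_a))\big|^2\,dm\\
&=\liminf_{j\to\infty}\sum_l\E(\Psi_{\tau_j,l}\circ\Phi)\leq2\nu.
\end{split}\]
This proves (b).

If the two limits are the same, then $\Phi$ is the identity and $|d\Phi|^2=\dim Y=k$. Hence $k\leq2\nu$.

Assume now that $k=2\nu$, and let $s_1,\dots,s_k>0$ be the singular values of $d\Phi$. We apply (b) to $\Phi$ and to $\Phi^{-1}$. Since $\Phi$ preserves the measures, adding the two inequalities gives
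$$\int_Y\sum_a\left(s_a-s_a^{-1}\right)^2dm\leq4\nu-2k=0.$$
So $d\Phi$ is an isometry almost everywhere.

Let $y'\in Y'$ and $u=d'(y',\cdot)$. This function is a uniform limit of distance functions $u_i$ of $g_i'$, which satisfy $|\nabla u_i|^2_{g_i}\leq\rho_i$. By \eqref{traceest} and \eqref{lsc}, we have $u\circ\Phi\in W^{1,2}(Y)$. By \eqref{chain}, $|d(u\circ\Phi)|\leq1$ almost everywhere, and by (L4) the function $u\circ\Phi$ has a $1$-Lipschitz representative.

Letting $y'$ range over a countable dense set, we see that $\Phi$ is $1$-Lipschitz on a set of full measure. The same is true of $\Phi^{-1}$. Both $m$ and $m'$ have full support, so $\Phi$ agrees almost everywhere with a measure-preserving isometry of $Y$ onto $Y'$. Finally, every subsequence of an admissible sequence has a convergent subsequence, and we have shown that all the limits are isomorphic. Hence every admissible sequence converges to this common limit.
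\end{proof}

\end{document}
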